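\documentclass[a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem*{thm}{Theorem}
\newtheorem*{prop}{Proposition}
\newtheorem*{lem}{Lemma}
\newtheorem*{dfn}{Definition}
\newtheorem*{rem}{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\M}{\mathfrak{M}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\bw}{\mathbf{w}}
\newcommand{\bl}{{\boldsymbol{\lambda}}}
\newcommand{\bm}{{\boldsymbol{\mu}}}
\newcommand{\ct}{\mathrm{ct}}
\newcommand{\sA}{\mathsf{A}}
\newcommand{\sR}{\mathsf{R}}
\newcommand{\sC}{\mathsf{C}}
\newcommand{\ws}{\mathsf{s}}

\title{Quantum cohomology of cyclic quiver varieties,\\Fock space and generation by divisors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

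\begin{abstract}
Maulik and Okounkov asked whether the equivariant quantum cohomology of a Nakajima quiver variety is always generated by divisors.

We show that the answer is no, and we find all the exceptions for cyclic quivers with arbitrary framing. To do so we attach to each torus fixed point a simultaneous eigenvector of the quantum divisors on a tensor product of Fock spaces. Two fixed points have the same eigenvalues exactly when they are placements of non-attacking rooks on the same rows and columns of a certain board.
\end{abstract}

\tableofcontents

\section{Introduction}

The \textbf{quantum cohomology} of a Nakajima quiver variety is governed by a Yangian. Maulik and Okounkov used this to compute quantum multiplication by divisors for every quiver. They then asked (\cite{MO}, \S1.3.4, Question 1) whether these operators have simple joint spectrum, or equivalently whether divisors generate the quantum cohomology ring. A positive answer would reduce the whole ring to their formula.

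For the quiver with one vertex and one loop the answer is positive. This is due to Okounkov--Pandharipande \cite{OP} for Hilbert schemes, and to Maulik--Okounkov (\cite{MO}, Theorem 1.3.3) for any framing. For cyclic quivers with one-dimensional framing, a positive answer was conjectured by Maulik--Oblomkov \cite{MOb} and by Zhou--Zong \cite{ZZ}. We know of no counterexample in the literature, for any quiver.

\medskip

In this paper we answer the question negatively, and we solve it completely for the cyclic quiver with $l\geq2$ vertices and a framing $\bw$ of any dimension $r$. Divisors generate the quantum cohomology of $\M(\bv,\bw)$ unless
\[
\bw=r\Lambda_\kappa,\qquad \bv=r\gamma+n\delta,\qquad 2\leq n\leq\min(l,r),
\]
where $\gamma$ is the dimension vector of an $l$-core of charge $\kappa$. In these cases they generate a subring of codimension $\binom ln\binom rn(n!-1)$ (Theorem \ref{main}). The smallest exception is the eightfold with $l=2$, $\bv=(2,2)$, $\bw=(2,0)$. Its ring has dimension $16$, and the divisors generate a subring of dimension $15$.

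\medskip

Nagao \cite{Na} built \textbf{simultaneous eigenvectors} on the q-Fock space from nonsymmetric Macdonald polynomials, showed that their spectrum is multiplicity free, and identified them with the torus fixed points of cyclic quiver varieties. This turns geometric operators into operations on Young diagrams. We use his identification in the cohomological form given by Kodera \cite{Ko}.

At nonzero K\"ahler parameters the eigenvectors deform, and they stay labelled by fixed points. On one hand, the Fock space lets us compute the first terms of their eigenvalues, and so separate most of them. On the other hand, we construct further eigenvectors of the divisors as Slater determinants. Each of these involves $n!$ fixed points, which must therefore share an eigenvalue.

Perturbation in the equivariant parameters is also the tool in \cite{OP}, \cite{MOb} and \cite{MO}. The new ingredients here are the determinants, and the use of Galois conjugation to reach diagrams for which low order perturbation suffices.

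\medskip

In \S\ref{prelim} and \S\ref{review} we fix notation and state the results that we quote. In \S\ref{eigen} we construct and expand the eigenvectors, and in \S\ref{multiple} we exhibit the multiple eigenvalues. In \S\ref{rankone} we study a single tensor factor, and in \S\ref{class} we show that there are no other coincidences.

\section{Preliminaries}\label{prelim}

\subsection{Young diagrams and real roots}

\subsubsection{}

Fix $l\geq2$ and put $I=\Z/l\Z$. The $i$-th coordinate vector of $\Z^I$ is written $\alpha_i$ as a dimension vector and $\Lambda_i$ as a framing vector. Let $\delta=\sum\alpha_i$, let $(\ ,\ )$ be the dot product, and let $\sC$ be the Cartan matrix of type $\hat A_{l-1}$.

Fix charges $\kappa_1,\ldots,\kappa_r\in\{0,\ldots,l-1\}$ and put $\bw=\sum\Lambda_{\kappa_j}$. We consider tuples $\bl=(\lambda^1,\ldots,\lambda^r)$ of Young diagrams. A node $(x,y)\in\Z_{\geq0}^2$ of $\lambda^j$ has \textbf{content} $x-y$ and \textbf{index} $\kappa_j+x-y$. It is an $i$-node if its index is $i$ modulo $l$. Let $\bv_j\in\Z^I$ count the nodes of $\lambda^j$ of each residue, and put
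\[
h_j=\Lambda_{\kappa_j}-\sC\bv_j,\qquad\text{so that }(h_j,\delta)=1.
\]
The integers $\kappa_j+\lambda^j_s-s$ ($s\geq1$) are the \textbf{beads} of $\lambda^j$, and the other integers are its \textbf{holes}. Moving a bead from $k-1$ to $k$ adds a node of index $k$.

\subsubsection{}\label{sites}

For $L>0$ not divisible by $l$, put $\alpha(p,L)=\alpha_{p+1}+\cdots+\alpha_{p+L}$ and $\alpha(p+L,-L)=-\alpha(p,L)$. These are the real roots.

Let $\alpha=\alpha(p,L)$, with $L$ of either sign. An \textbf{$\alpha$-site} of $\bl$ is a pair $X=(j,p')$ with $p'\equiv p \pmod l$ such that exactly one of $p'$, $p'+L$ is a bead of $\lambda^j$. It is \textbf{addable} if that bead is $p'$, and \textbf{removable} otherwise. In $\lambda^j$ the addable sites outnumber the removable ones by $(h_j,\alpha)$. An \textbf{$\alpha$-move} switches the bead and the hole at one removable site and at one addable site.

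With variables $t,a_1,\ldots,a_r$ we put $\chi(X)=a_j+t(p'-\kappa_j)$ and
\[
n_\alpha(\bl)=\sharp\{\text{removable sites}\},\qquad
m_\alpha(\bl)=\sum_{R\text{ removable}}\ \sum_{A\text{ addable}}\frac1{\chi(R)-\chi(A)}.
\]
We have $n_{-\alpha}=n_\alpha+\sum_j(h_j,\alpha)$ and $m_{-\alpha}=-m_\alpha$.

\subsubsection{}\label{runners}

Consider one diagram $\lambda$, of charge $\kappa$. The residue classes $\rho\in I$ are called \textbf{runners}. Pushing all beads down their runners gives the $l$-core of $\lambda$. Let $p_\rho$ be the lowest hole of the core on the runner $\rho$, and call $y$ the \textbf{level} of $p_\rho+ly$. The levels of the beads of $\lambda$ on $\rho$ are the beads of a diagram $\lambda[\rho]$ of charge $0$.

We call $n=\sum_\rho|\lambda[\rho]|$ the \textbf{size} of $\lambda$. Its dimension vector is $\bv=\gamma+n\delta$, where $\gamma$ is that of the core, and $n=(\Lambda_\kappa,\bv)-\frac12(\bv,\sC\bv)$. The vector $h=\Lambda_\kappa-\sC\bv$ determines the charge and the core, and conversely. The diagram of size $1$ with $\lambda[\rho]\neq\emptyset$ is denoted by $\square_\rho$.

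For $\rho\neq\rho'$ and $d\in\Z$ let $\alpha^d_{\rho\rho'}=\alpha(p_\rho,\,p_{\rho'}+ld-p_\rho)$. Its sites compare a level $y$ of $\rho$ with the level $y+d$ of $\rho'$, and we call $y$ the level of the site. We have
\[
\alpha^d_{\rho\rho'}=\alpha^0_{\rho\rho'}+d\delta,\qquad \alpha^0_{\rho'\rho}=-\alpha^0_{\rho\rho'},\qquad (h,\alpha^d_{\rho\rho'})=d .
\]
The largest $d$ for which $\lambda$ has a removable $\alpha^d_{\rho\rho'}$-site is
\begin{equation}\label{reach}
d_{\rho\rho'}(\lambda)=\ell(\lambda[\rho])+\lambda[\rho']_1-1,
\end{equation}
where $\ell$ is the number of rows. For this $d$ the removable site is unique. It pairs the lowest hole of $\rho$ with the highest bead of $\rho'$.

\begin{dfn}
A tuple $\bl$ is a \textbf{rook placement} if all $\lambda^j$ have the same charge and core, all have size at most $1$, and those of size $1$ are distinct. If $\lambda^j=\square_\rho$ we say that there is a rook in row $\rho$ and column $j$.
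\end{dfn}

\subsection{Quiver varieties}

\subsubsection{}

Let $\M(\bv,\bw)$ be the Nakajima variety of the cyclic quiver, for the stability condition that the framing generates the representation. The torus $T=(\C^*)^2\times(\C^*)^r$ acts on it, with equivariant parameters $t_1,t_2,a_1,\ldots,a_r$. The fixed points are the tuples $\bl$ with $\sum\bv_j=\bv$. An $i$-node $(x,y)$ of $\lambda^j$ contributes the weight $a_j+xt_1+yt_2$ to the tautological bundle $\V_i$.

We use the coordinates $t=t_1$ and $\hbar=\pm(t_1+t_2)$, with the sign fixed in \ref{formula}. Put $\K=\C(t,\hbar,a)$ and $\OO=\C[t,\hbar,a]_{(\hbar)}$. A bar denotes reduction modulo $\hbar$. The fixed point classes $[\bl]$ form a basis of
\[
H(\bw)=\bigoplus_\bv H^*_T(\M(\bv,\bw))\otimes\K .
\]
The tangent weights are units of $\OO$. So an operator on non-localized cohomology has entries in $\OO$ in this basis.

\subsubsection{}\label{classical}

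Let $\xi=(\xi_i)_{i\in I}$ be indeterminates, and let $C_\xi$ be the cup product with $\sum\xi_ic_1(\V_i)$. Its eigenvalue on $[\bl]$ is $c_\bl=\sum\xi_ic_{\bl,i}$, where $c_{\bl,i}$ is the sum of the weights of the $i$-nodes. If $\bm$ is obtained from $\bl$ by the $\alpha$-move at a removable site $R$ and an addable site $A$, and $\alpha>0$, then
\begin{equation}\label{cdiff}
\bar c_\bl-\bar c_\bm=(\xi,\alpha)\,(\chi(R)-\chi(A)).
\end{equation}

\begin{lem}
Consider the tuples with a given $\bv$ whose diagrams all have a given charge and core. Put $N_\rho=\sum_j|\lambda^j[\rho]|$. Then $\bar c_{\bl,\rho}-\bar c_{\bl,\rho+1}-ltN_\rho$ does not depend on $\bl$. If $r=1$, then $\bar c_\lambda$ also determines the sum $\ct(\lambda)$ of the contents of the nodes of all $\lambda[\rho]$.
\end{lem}
\begin{proof}
A node of content $k$ in $\lambda^j[\rho]$ accounts for $l$ nodes of $\lambda^j$, with consecutive indices ending at $p_\rho+lk$. Among them, the index of residue $i$ minus the index of residue $i+1$ is $l-1$ for $i=\rho$ and $-1$ otherwise. This gives the first claim. For $r=1$ it also gives $\sum_i\bar c_{\lambda,i}=l^2t\,\ct(\lambda)+lt\sum_\rho p_\rho N_\rho+\text{const}$.
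\end{proof}

\section{Quantum multiplication by divisors}\label{review}

This section collects the known results that we use. They come from \cite{MO} unless another source is named.

\subsection{The formula of Maulik and Okounkov}

\subsubsection{}\label{formula}

A Lie algebra with an invariant form acts on each $H(\bw)$, extending Nakajima's action of $\hat{\mathfrak{sl}}_l$. Apart from its Cartan part it is $\hat{\mathfrak{gl}}_l$ (\cite{BD}, \cite{SV}). Thus its roots are the real roots, with multiplicity $1$, and the $k\delta$ ($k\neq0$), with multiplicity $l$. The root spaces of $\pm\delta$ are abelian.

For $\alpha>0$ choose dual bases $e_{\alpha,p}$ and $f_{\alpha,p}$ of the root spaces that lower and raise $\bv$ by $\alpha$. We choose the signs of the form and of $\hbar$ so that
\[
[e_{\alpha,p},f_{\alpha,p'}]=\delta_{pp'}\,(\bw-\sC\bv,\alpha).
\]
The operator $\Omega_\alpha=\sum_pf_{\alpha,p}e_{\alpha,p}$ acts on non-localized cohomology. Let $z=(z_i)_{i\in I}$ be the K\"ahler parameters and put $\phi_\alpha=z^\alpha/(1-z^\alpha)$.

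\begin{thm}(\cite{MO} Theorem 1.3.2)
Up to the signs of the $z_i$ and the addition of a scalar, quantum multiplication by $\sum\xi_ic_1(\V_i)$ is
\[
Q_\xi=C_\xi-\hbar\sum_{\alpha>0}(\xi,\alpha)\,\phi_\alpha\,\Omega_\alpha .
\]
\end{thm}

The sum is finite for each $\bv$. So the characteristic polynomial $P$ of $Q_\xi$ has coefficients in $\C[t,\hbar,a,\xi][z,(1-z^\alpha)^{-1}]$. This ring is normal, so the same holds for every monic factor of $P$ over its fraction field.

\subsubsection{}\label{tensor}

Stable envelopes identify $H(\bw)$ with $H(\Lambda_{\kappa_1})\otimes\cdots\otimes H(\Lambda_{\kappa_r})$ as modules over the Lie algebra. In the fixed point bases this identification is diagonal modulo $\hbar$. Let $Q_\xi^{(j)}$ be the operator of the $j$-th factor, taken with framing parameter $0$, and put $X^\alpha_{jk}=\sum_pf^{(j)}_{\alpha,p}e^{(k)}_{\alpha,p}$. The coproduct formula for $C_\xi$ (\cite{MO} \S10.1) gives, for a suitable chamber,
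\begin{equation}\label{Qtensor}
Q_\xi=\sum_j\Bigl(a_j(\xi,\bv_j)+Q_\xi^{(j)}\Bigr)+V,\qquad
V=-\hbar\sum_{\alpha>0}(\xi,\alpha)\sum_{j<k}\frac{z^\alpha X^\alpha_{jk}+X^\alpha_{kj}}{1-z^\alpha}.
\end{equation}

\subsubsection{}\label{weyl}

Write $e_i,f_i$ for the root vectors of $\alpha_i$, and put $\ws_i=\exp(e_i)\exp(-f_i)\exp(e_i)$. The simple reflection $s_i$ acts on $\xi$ and $z$ by $(s_i\xi,\alpha)=(\xi,s_i\alpha)$ and $(s_iz)^\alpha=z^{s_i\alpha}$. On each weight space
\begin{equation}\label{cov}
\ws_i\,Q_\xi(z)\,\ws_i^{-1}=Q_{s_i\xi}(s_iz)+\text{scalar}.
\end{equation}
This is the flop covariance of \cite{MO} \S1.3.2. Indeed the terms with $\alpha\neq\alpha_i$ are permuted, and what remains is $\ws_iC_\xi\ws_i^{-1}=C_{s_i\xi}-\hbar\xi_i\Omega_{\alpha_i}+\text{scalar}$. For $\xi_i=0$ this holds because $C_\xi$ commutes with $e_i$ and $f_i$. For $\xi=\sC\alpha_i$ it is an identity in the Yangian of $\mathfrak{sl}_2$ at the vertex $i$ (\cite{Va}), namely the equivariance of the trigonometric Casimir connection (\cite{TL}).

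\subsection{Transfer matrices and the Fock space}

\subsubsection{}\label{baxter}

Let $R(u)$ be the geometric R-matrix on $H(\Lambda_i)\otimes H(\bw)$, and put $T_i(u)=\mathrm{tr}_{H(\Lambda_i)}\,z^{\bv}R(u)$. This is a power series in $z$ whose coefficients are rational in $u$. We use four properties (\cite{MO} Chapters 3--6 and Theorem 1.3.1).
\begin{enumerate}
\item[(T1)] The $T_i(u)$ commute with each other and with $Q_\xi$.
\item[(T2)] At $z=0$, $T_i(u)$ is diagonal in the basis $[\bl]$. Up to a shift of $u$ by a multiple of $\hbar$, its eigenvalue is $\prod(1+\hbar/(u-x))^{\pm1}$, where $x$ runs over the weights of the $i$-nodes.
\item[(T3)] In the basis $[\bl]$, $T_i(u)$ is regular at $\hbar=0$. It is the scalar $\mathrm{tr}\,z^\bv$ modulo $\hbar$, and it is diagonal modulo $\hbar^2$.
\item[(T4)] Under \ref{tensor}, $R(u)$ is an ordered product of R-matrices $R_{0j}(u-a_j)$ of the factors, and $R_{0j}(\infty)=1$.
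\end{enumerate}
Property (T3) holds because $R(u)$ is a ratio of two stable envelopes. These are triangular in opposite directions with respect to the dimension vector of $H(\Lambda_i)$, and their off-diagonal blocks are divisible by $\hbar$.

\subsubsection{}\label{fock}

The \textbf{Fock space} of charge $\kappa$ is the space of semi-infinite wedges. It has a basis $u_\lambda$ on which $f_i$ adds and $e_i$ removes $i$-nodes, with coefficient $1$. Uglov \cite{Ug} constructed simultaneous eigenvectors $P_\lambda$ of the Gelfand--Zetlin subalgebra of a Yangian acting through Dunkl--Cherednik operators. They are the degenerate form of the vectors of \cite{Na}, and $P_\lambda=u_\lambda$ at $\hbar=0$.

\begin{thm}(\cite{Ko}, following \cite{Na})
There is an isomorphism of $\hat{\mathfrak{sl}}_l$-modules from $H(\Lambda_\kappa)$ to the Fock space which sends $[\lambda]$ to $P_\lambda$ times a unit of $\OO$.
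\end{thm}

Since $e_i$ and $f_i$ are Hecke correspondences, they remove and add one $i$-node in the basis $[\lambda]$ for all values of $\hbar$.

\begin{lem}
\begin{enumerate}
\item[(1)] Modulo $\hbar$, $\ws_i$ is a monomial matrix. It exchanges the positions $k-1$ and $k$ for all $k\equiv i$, and so takes $\alpha$-sites to $s_i\alpha$-sites of the same kind.
\item[(2)] For a positive real root $\alpha$ we have $(\bar\Omega_\alpha)_{\bl\bl}=n_\alpha(\bl)$. For $\bm\neq\bl$ the product $(\bar\Omega_\alpha)_{\bl\bm}(\bar\Omega_\alpha)_{\bm\bl}$ is $1$ if $\bm$ is obtained from $\bl$ by an $\alpha$-move, and $0$ otherwise.
\end{enumerate}
\end{lem}
\begin{proof}
By the theorem and \ref{tensor}, modulo $\hbar$ a rescaling of the basis $[\bl]$ is the wedge basis of a tensor product of Fock spaces. There each $\alpha_i$-site is a two-dimensional representation of $e_i,f_i$. This gives (1), and (2) for simple roots. Conjugation by the $\ws_i$ gives (2) in general. The argument does not depend on the signs chosen for the Hecke operators.
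\end{proof}

\section{Simultaneous eigenvectors}\label{eigen}

We now deform the fixed point classes to eigenvectors of $Q_\xi$. As in \cite{Na}, the labelling rests on a multiplicity free spectrum. Here it is the spectrum of the transfer matrices. We then expand the eigenvalues of $Q_\xi$ at $\hbar=0$ and at $a=\infty$.

\subsection{Construction}

\subsubsection{}\label{construction}

To expand at $a=\infty$ we substitute $a_j=b_j/\tau$, with new variables $b_j$ and $\tau$.

\begin{prop}
\begin{enumerate}
\item[(1)] There is a basis $\{\Psi^\bl\}$ of simultaneous eigenvectors of the $T_i(u)$ and $Q_\xi$, with coordinates in $\OO[[z]]$, such that $\Psi^\bl\equiv[\bl]$ both modulo $z$ and modulo $\hbar$.
\item[(2)] In the tensor product \ref{tensor}, a multiple of $\Psi^\bl$ has coordinates in $\C(t,\hbar,b)[[z,\tau]]$ and is congruent to $\Psi^{\lambda^1}\otimes\cdots\otimes\Psi^{\lambda^r}$ modulo $\tau$.
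\end{enumerate}
\end{prop}
\begin{proof}
(1) Consider the operators $\hbar^{-1}(T_i(u)-\mathrm{tr}\,z^\bv)$. By (T2) and (T3) they are regular at $\hbar=0$, and they are diagonal both modulo $z$ and modulo $\hbar$. Modulo $(z,\hbar)$ the eigenvalue is $\pm\sum(u-\bar x)^{-1}$, summed over the $i$-nodes. These functions determine the number of nodes on each diagonal of each $\lambda^j$, hence $\bl$.

So a generic linear combination of finitely many of their values has, at $z=0$, eigenvalues whose differences are units of $\OO$. Its eigenvector with $[\bl]$-coordinate $1$ is found order by order in $z$, and it is unique. Uniqueness modulo $\hbar$ gives $\Psi^\bl\equiv[\bl]$ modulo $\hbar$. By (T1) this basis diagonalizes all the operators.

(2) By (T4), $T_i(a_j+u)$ is regular at $\tau=0$, and its value there is the transfer matrix of the $j$-th factor. At $z=\tau=0$ these operators separate the tuples. We can therefore repeat the construction over $\C(t,\hbar,b)[[z,\tau]]$. The labels agree with those of (1) by (T2).
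\end{proof}

Let $E_\bl$ be the eigenvalue of $Q_\xi$ on $\Psi^\bl$. It is linear in $\xi$, so it records the joint eigenvalue of all the $c_1(\V_i)$. These classes span $H^2_T$ modulo constants (\cite{MN}). Hence, over the fraction field of $\K[[z]]$, \emph{the dimension of the subring generated by divisors is the number of distinct $E_\bl$.}

\subsection{Expansions of the eigenvalues}

\subsubsection{}\label{hexp}

\begin{prop}
Write $E_\bl=\bar c_\bl+\hbar E'_\bl+\hbar^2E''_\bl+O(\hbar^3)$.
\begin{enumerate}
\item[(1)] $E_\bl\equiv(Q_\xi)_{\bl\bl}$ modulo $\hbar^2$, and $E'_\bl$, $E''_\bl$ are rational in $z$.
\item[(2)] Let $\alpha$ be a positive real root. Along $z^\alpha=1$ we have, up to poles of lower order,
\[
E'_\bl\sim-(\xi,\alpha)\,n_\alpha(\bl)\,\phi_\alpha,\qquad
E''_\bl\sim(\xi,\alpha)\,m_\alpha(\bl)\,\phi_\alpha^2 .
\]
\end{enumerate}
\end{prop}
\begin{proof}
Write $Q_\xi=C_\xi+\hbar U$ and $\Psi^\bl=[\bl]+\hbar\sum_{\bm\neq\bl}\psi_\bm[\bm]$. The eigenvalue equation gives
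\[
E_\bl=c_\bl+\hbar U_{\bl\bl}+\hbar^2\sum_{\bm\neq\bl}U_{\bl\bm}\psi_\bm,\qquad
(\bar c_\bl-\bar c_\bm)\bar\psi_\bm=\bar U_{\bm\bl}.
\]
If $\bar c_\bl=\bar c_\bm$ then $\bar U_{\bm\bl}=0$. Exchanging $\bl$ and $\bm$, also $\bar U_{\bl\bm}=0$. Therefore
\[
E_\bl\equiv c_\bl+\hbar U_{\bl\bl}+\hbar^2\sum_{\bar c_\bm\neq\bar c_\bl}\frac{\bar U_{\bl\bm}\bar U_{\bm\bl}}{\bar c_\bl-\bar c_\bm}\pmod{\hbar^3},
\]
which proves (1). A real root is primitive, and no other positive root is proportional to it. So $\phi_\alpha$ is the only $\phi_\beta$ with a pole along $z^\alpha=1$. Now (2) follows from Lemma \ref{fock} and \eqref{cdiff}.
\end{proof}

We call $E_\bl$ modulo $\hbar^2$ the \textbf{jet} of $\bl$. For a given $\bv$, it determines $\bar c_\bl$ and $n_\alpha(\bl)$ for every real root $\alpha$.

\subsubsection{}\label{aexp}

For $h\in\Z^I$ let $\partial_h$ be the derivation with $\partial_hz^\alpha=(h,\alpha)z^\alpha$. Let $E_{\lambda^j}$ denote the eigenvalue of $Q_\xi^{(j)}$.

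\begin{prop}
\[
E_\bl=\frac1\tau\sum_jb_j(\xi,\bv_j)+\sum_jE_{\lambda^j}
-\tau\hbar\sum_{j<k}\frac{\partial_{h_k}E_{\lambda^j}-\partial_{h_j}E_{\lambda^k}}{b_j-b_k}+O(\tau^2).
\]
\end{prop}
\begin{proof}
By \eqref{Qtensor}, $\tau Q_\xi=D+\tau(\sum Q_\xi^{(j)}+V)$ with $D=\sum b_j(\xi,\bv_j)$. The operator $X^\alpha_{jk}$ raises the eigenvalue of $D$ by $(b_j-b_k)(\xi,\alpha)$.

Expand the eigenvector of Proposition \ref{construction} (2) as $\psi_0+\tau\psi_1+\cdots$. Let $D_0$ be the eigenvalue of $D$ on $\psi_0$, and let $\psi_0^*$ be the covector dual to $\psi_0$ in the basis of pure tensors of eigenvectors. The equations of order $0$ and $1$ in $\tau$ give the first two terms of $E_\bl$. They also show that the part of $\psi_1$ outside the $D_0$-eigenspace is $(D_0-D)^{-1}V\psi_0$.

Apply $\psi_0^*$ to the equation of order $2$. The coefficient of $\tau$ in $E_\bl$ is found to be
\[
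\psi_0^*V(D_0-D)^{-1}V\psi_0=\sum_{j<k}\frac{\hbar^2}{b_j-b_k}\sum_{\alpha>0}\frac{(\xi,\alpha)z^\alpha}{(1-z^\alpha)^2}\;\psi_0^*[X^\alpha_{jk},X^\alpha_{kj}]\psi_0 .
\]
The commutation relation in \ref{formula} gives
\[
[X^\alpha_{jk},X^\alpha_{kj}]=(h_k,\alpha)\,\Omega_\alpha^{(j)}-(h_j,\alpha)\,\Omega_\alpha^{(k)} .
\]
To conclude, note that $\partial_hQ_\xi^{(j)}=-\hbar\sum_\alpha(\xi,\alpha)(h,\alpha)z^\alpha(1-z^\alpha)^{-2}\Omega_\alpha^{(j)}$ and that $\psi_0^*(\partial_hQ_\xi^{(j)})\psi_0=\partial_hE_{\lambda^j}$.
\end{proof}

\section{Multiple eigenvalues}\label{multiple}

In this section all charges equal $\kappa$, and $\bv=r\gamma+n\delta$ for a core with dimension vector $\gamma$. We find a subspace on which the tensor factors do not interact, and we diagonalize $Q_\xi$ on it by determinants.

\subsection{Slater determinants}

\subsubsection{}\label{slater}

Let $\F_0$ and $\F_1$ be the weight spaces of $H(\Lambda_\kappa)$ with dimension vectors $\gamma$ and $\gamma+\delta$. Then $\F_0$ is spanned by one vector $v_0$, and $\dim\F_1=l$. Let $\epsilon_1,\ldots,\epsilon_r$ be the standard basis of $\K^r$. For distinct $j_1,\ldots,j_n$ define
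\[
\iota\bigl(x_1\wedge\cdots\wedge x_n\otimes\epsilon_{j_1}\wedge\cdots\wedge\epsilon_{j_n}\bigr)
=\sum_{\pi\in\mathfrak S_n}\mathrm{sgn}(\pi)\,x_{\pi(1)}^{(j_1)}\cdots x_{\pi(n)}^{(j_n)}\qquad(x_s\in\F_1).
\]
Here $x^{(j)}$ means $x$ in the $j$-th tensor factor, and the remaining factors contain $v_0$. This is an injection $\iota\colon\wedge^n\F_1\otimes\wedge^n\K^r\to H(\bw)$. Let $\mathsf E_{jk}$ be the matrix units, acting on $\wedge^n\K^r$ as derivations.

\begin{lem}
For $j\neq k$ we have $X^\delta_{jk}\circ\iota=\iota\circ(1\otimes\mathsf E_{jk})$, and $X^\alpha_{jk}\circ\iota=0$ for every other positive root $\alpha$.
\end{lem}
\begin{proof}
Put $h=\Lambda_\kappa-\sC\gamma$, and let $\alpha$ be real. By the formula for the size in \ref{runners}, the dimension vector $\gamma+s\delta\mp\alpha$ has size $s-1\mp(h,\alpha)$. Its weight space is zero if this number is negative, and is a line if it is zero.

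So if $(h,\alpha)\neq0$, one of $e_\alpha$, $f_\alpha$ kills $\F_0\oplus\F_1$. If $(h,\alpha)=0$, both kill $\F_0$, and both have rank at most $1$ on $\F_1$. Their kernels in $\F_1$ coincide, since $\F_1$ has weight $0$ for the corresponding $\mathfrak{sl}_2$. Hence $f_\alpha\otimes e_\alpha$ kills the antisymmetric tensors in $\F_1\otimes\F_1$. In each case $X^\alpha_{jk}\circ\iota=0$.

The operators $e_{s\delta,p}$ with $s\geq2$ kill $\F_0\oplus\F_1$, and $e_{\delta,p}$ kills $\F_0$. The vectors $v_p=f_{\delta,p}v_0$ satisfy $e_{\delta,p}v_{p'}=\delta_{pp'}v_0$, so they form a basis of $\F_1$. In the factors $j,k$ the operator $X^\delta_{jk}$ acts by
\[
x\otimes v_0\mapsto0,\qquad v_0\otimes v_p\mapsto v_p\otimes v_0,\qquad v_{p'}\otimes v_p\mapsto f_{\delta,p}f_{\delta,p'}v_0\otimes v_0 .
\]
The last expression is symmetric in $p,p'$, so antisymmetric tensors are killed. This is the action of $\mathsf E_{jk}$.
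\end{proof}

\subsubsection{}\label{rooks}

\begin{thm}
Rook placements that occupy the same rows and the same columns have the same eigenvalue $E_\bl$.
\end{thm}
\begin{proof}
By \eqref{Qtensor} and the lemma, $Q_\xi$ preserves the image of $\iota$. Up to a scalar it acts there as the sum of two derivations. The first is induced by the rank one operator $Q_\xi|_{\F_1}$ on $\wedge^n\F_1$. The second is induced on $\wedge^n\K^r$ by $(\xi,\delta)Y$, where
\[
Y=\sum_ja_j\mathsf E_{jj}-\hbar\sum_{j<k}\frac{z^\delta\mathsf E_{jk}+\mathsf E_{kj}}{1-z^\delta}.
\]
The matrix $Y$ has eigenvectors $y_j$ over $\C(t,\hbar,b)[[z,\tau]]$ with $y_j\equiv\epsilon_j$ modulo $\tau$. So for distinct rows $\rho_s$ and distinct columns $j_s$,
\[
\iota\bigl(\Psi^{\square_{\rho_1}}\wedge\cdots\wedge\Psi^{\square_{\rho_n}}\otimes y_{j_1}\wedge\cdots\wedge y_{j_n}\bigr)
\]
is an eigenvector of $Q_\xi$. By Proposition \ref{construction} (2), it is congruent modulo $\tau$ to $\sum\pm\Psi^\bl$, summed over the $n!$ placements on these rows and columns. Each of these $\Psi^\bl$ therefore occurs in it with a nonzero coefficient. Hence they all have the same eigenvalue.
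\end{proof}

\begin{rem}
For $l=n=2$ and the empty core, the failure of generation can be seen without \S\ref{review}. Let $V_0,V_1$ be the planes at the two vertices. A point of $\M(2\delta,r\Lambda_0)$ is given, up to $GL(V_0)$, by
\begin{itemize}
\item the kernel $K$ of the surjection $V_0\otimes\C^2\to V_1$,
\item an endomorphism $A$ of $V_0\otimes\C^2$ with $\mathrm{im}A\subset K\subset\ker A$, and
\item framing maps $\imath,\jmath$ with $\mathrm{tr}_{\C^2}A=\imath\jmath$.
\end{itemize}
Stability says that $A$ preserves $S\otimes\C^2$ for no proper subspace $S\supset\mathrm{im}\,\imath$ of $V_0$.

The space $V_0\otimes\C^2$ has a symmetric form, canonical up to a scalar. The map $(K,A)\mapsto(K^\perp,-A^*)$ preserves all the conditions, because $\mathrm{tr}_{\C^2}A$ is traceless and $S\otimes\C^2$ is maximal isotropic for a line $S$. This $T$-equivariant involution fixes $\det\V_0$ and $\det\V_1$. It exchanges the fixed points $((2),(1,1),\emptyset,\ldots)$ and $((1,1),(2),\emptyset,\ldots)$. So it induces a nontrivial automorphism of the quantum cohomology that fixes every divisor.
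\end{rem}

\section{A single tensor factor}\label{rankone}

In this section $r=1$ and $a_1=0$. We fix a dimension vector $\gamma+n\delta$ with $n\geq1$, and put $h=\Lambda_\kappa-\sC\gamma$ and $\LL=\C(t,\hbar,\xi,z)$. Proposition \ref{aexp} only controls derivatives of the eigenvalues of the factors. To make use of it, we show that these eigenvalues are all conjugate over $\LL$.

\subsection{Conjugate eigenvalues}

\subsubsection{}\label{move}

\begin{lem}
Let $P_0\in\LL[X]$ be a monic factor of $P$ with $P_0(E_\lambda)=0$, and let $\alpha$ be a real root with $n_\alpha(\lambda)=1$. There is a diagram $\lambda'$, with the same jet as $\lambda$, that has the following property. For each $\mu$ obtained from $\lambda'$ by an $\alpha$-move, $P_0$ has a root congruent to $\bar c_\mu$ modulo $\hbar$.
\end{lem}
\begin{proof}
We only use that some root of $P_0$ has the jet of $\lambda$. In this form the statement is compatible with \eqref{cov}. Indeed jets are rational in $z$, so the jets of the roots of $P_0$ do not depend on the point at which we expand in $z$. They are diagonal entries of $Q_\xi$ modulo $\hbar^2$. Since $Q_\xi$ is diagonal modulo $\hbar$ and $\ws_i$ is monomial modulo $\hbar$, conjugation by $\ws_i$ permutes these entries as in Lemma \ref{fock} (1). After changing the core, we may thus assume that $\alpha=\alpha_i$.

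Let $E_{\lambda'}$ be a root of $P_0$ with the given jet. Then $\lambda'$ has exactly one removable $i$-node. Let $\nu$ be $\lambda'$ with this node removed, and let $B$ be the set of diagrams obtained from $\nu$ by adding an $i$-node.

Put $z_k=0$ for $k\neq i$. Then $Q_\xi=C_\xi-\hbar\xi_i\phi_{\alpha_i}f_ie_i$, and $B$ is a block of this matrix. On this block $f_ie_i$ has rank one, and its diagonal entries $\omega_\mu$ are congruent to $1$ modulo $\hbar$. So the characteristic polynomial of the block is
\[
\prod_{\mu\in B}(X-c_\mu)+\hbar\xi_i\phi_{\alpha_i}\sum_{\mu\in B}\omega_\mu\prod_{\mu'\in B\setminus\mu}(X-c_{\mu'}).
\]
It has degree one in $\phi_{\alpha_i}$. Its two coefficients are coprime, because the $c_\mu$ are distinct. Hence it is irreducible over $\C(t,\hbar,\xi,z_i)$.

The vector $\Psi^{\lambda'}$ has a nonzero projection to the block. So the specialization of $E_{\lambda'}$ is a root of this polynomial, which therefore divides the specialization of $P_0$. Setting $z_i=0$, we see that each $c_\mu$ ($\mu\in B$) is a root of $P_0|_{z=0}$. It is then equal to $c_{\mu''}$ for some root $E_{\mu''}$ of $P_0$, and $E_{\mu''}\equiv\bar c_\mu$ modulo $\hbar$.
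\end{proof}

\subsubsection{}\label{irred}

\begin{prop}
$P$ is irreducible over $\LL$. Thus the $E_\lambda$ are distinct, and the Galois group of $P$ permutes the diagrams transitively.
\end{prop}
\begin{proof}
Let $P_0$ be a monic irreducible factor. Among its roots $E_\lambda$, choose one for which $(\ct(\lambda),|\lambda[0]|)$ is lexicographically maximal. By Lemma \ref{classical}, this pair depends only on $\bar c_\lambda$.

Let $\lambda[\rho]\neq\emptyset$ and $\rho'\neq\rho$. Apply Lemma \ref{move} to $\alpha=\alpha^d_{\rho\rho'}$ with $d=d_{\rho\rho'}(\lambda)\geq0$. The diagram $\lambda'$ has the same jet as $\lambda$. So it has the same $\ct$, the same numbers $N_i$ and the same $d_{\rho\rho'}$.

Its removable $\alpha$-site is at the level $y$ of the lowest hole of $\rho$. Since $\lambda'[\rho]\neq\emptyset$, the runner $\rho$ has a bead at some level $y'>y$. The site of level $y'$ is addable, because $y'+d$ lies above the highest bead of $\rho'$. The corresponding move takes a bead of $\rho$ from $y'$ to $y$, and a bead of $\rho'$ from $y+d$ to $y'+d$. It raises $\ct$ by $d(y'-y)$ and $N_{\rho'}$ by $y'-y$.

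By maximality $d=0$ and $\rho'\neq0$, for every such pair $(\rho,\rho')$. By \eqref{reach}, $\lambda[0]$ is then the row $(n)$, and the other $\lambda[\rho]$ are empty. So every irreducible factor of $P$ has this $E_\lambda$ as a root. It is a simple root of $P$, since no other diagram has $\ct=\binom n2$ and $N_0=n$.
\end{proof}

\subsection{Separation by a derivative}

\subsubsection{}\label{deriv}

\begin{prop}
Let $H\in\Z^I$ with $(H,\delta)\neq0$. If $\partial_HE_\lambda=\partial_HE_\mu$ for some $\lambda\neq\mu$, then $n=1$ and $H=(H,\delta)\,h$.
\end{prop}
\begin{proof}
Fix any $\rho\neq\rho'$ and put $\alpha=\alpha^{n-1}_{\rho\rho'}$. A derivation extends uniquely to an algebraic extension, so $\partial_H$ commutes with the Galois group. By Proposition \ref{irred} we may assume that $\lambda[\rho']=(n)$.

By \eqref{reach}, a diagram of size $n$ has a removable $\alpha$-site only if it consists of a row $(k)$ on $\rho'$ and a column $(1^{n-k})$ on $\rho$. Such a diagram has one removable site. Its addable sites are at the $k$ levels just below that site and the $n-k$ levels just above it. So
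\[
m_\alpha=\frac1{lt}\Bigl(\sum_{s=1}^k\frac1s-\sum_{s=1}^{n-k}\frac1s\Bigr).
\]
All other diagrams have $m_\alpha=0$. The value for $k=n$ is thus attained by $\lambda$ only, and $m_\alpha(\lambda)\neq m_\alpha(\mu)$.

Apply Proposition \ref{hexp} to the positive one of $\pm\alpha$. It shows that $E''_\lambda-E''_\mu$ has a pole along $z^\alpha=1$. This function is killed by $\partial_H$, so $(H,\alpha)=0$.

Hence $H$ is orthogonal to all the $\alpha^{n-1}_{\rho\rho'}$. From $\alpha^{n-1}_{\rho\rho'}+\alpha^{n-1}_{\rho'\rho}=2(n-1)\delta$ we get $n=1$. Finally, the roots $\alpha^0_{\rho\rho'}$ span the hyperplane orthogonal to $h$, and $(h,\delta)=1$.
\end{proof}

\section{Classification}\label{class}

We return to an arbitrary framing and show that Theorem \ref{rooks} accounts for all multiple eigenvalues. The expansion at $a=\infty$ forces all cores to agree. The poles of $m_\alpha$ in the framing parameters then force a rook placement.

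\subsection{Reduction to rook placements}

\subsubsection{}\label{samecore}

\begin{prop}
Let $E_\bl=E_\bm$ with $\bl\neq\bm$. Then $\lambda^j$ and $\mu^j$ have the same dimension vector for each $j$. All these diagrams have the same charge and core. If $\lambda^j\neq\mu^j$, then both have size $1$.
\end{prop}
\begin{proof}
Compare the expansions of Proposition \ref{aexp}. The leading term shows that the $\bv_j$ agree. Put $\Delta_j=E_{\lambda^j}-E_{\mu^j}$. The functions $1/(b_j-b_k)$ with $j<k$ are linearly independent, so the next two terms give
\[
\sum_j\Delta_j=0,\qquad\partial_{h_k}\Delta_j=\partial_{h_j}\Delta_k .
\]
Summing over $k$ gives $\partial_H\Delta_j=0$ for $H=\sum h_k$.

If $\lambda^j\neq\mu^j$, Proposition \ref{deriv} shows that the size is $1$ and that $h_j=H/r$. Fix such a $j$. If $\lambda^k=\mu^k$, then $\partial_{h_k}\Delta_j=0$, and the same proposition gives $h_k=h_j$. So all the $h_k$ equal $H/r$.
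\end{proof}

\subsubsection{}\label{galois}

Let $\sigma$ belong to the Galois group of the field generated over $\LL$ by the eigenvalues of the tensor factors. By Proposition \ref{irred} it permutes the diagrams of each dimension vector. We let it act on tuples componentwise.

\begin{lem}
If $E_\bl=E_\bm$, then $E_{\sigma\bl}=E_{\sigma\bm}$.
\end{lem}
\begin{proof}
Extend $\sigma$ to an automorphism, fixing $\LL(b)$, of an algebraically closed field $\mathbb F$ containing $\C(t,\hbar,\xi,b)[[z]]$. Let it act on $\mathbb F((\tau))$ coefficientwise. It fixes the matrix \eqref{Qtensor}. So it permutes the eigenspaces of this matrix, and also their limits at $\tau=0$.

By Proposition \ref{construction} (2), the limit of the $E$-eigenspace is spanned by the tensors $\Psi^{\lambda^1}\otimes\cdots\otimes\Psi^{\lambda^r}$ with $E_\bl=E$. Each factor has simple spectrum, so $\sigma$ sends the line of this tensor to the line labelled by $\sigma\bl$.
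\end{proof}

\subsubsection{}\label{small}

Suppose that all diagrams of $\bl$ have the same charge and core. For a real root $\alpha$, let $\sR_j(\zeta)$ and $\sA_j(\zeta)$ be the sums of $\zeta^{\text{level}}$ over the removable and the addable $\alpha$-sites of $\lambda^j$. For $j\neq k$ put
\[
G^\alpha_{jk}(\bl)=\sR_j(\zeta)\sA_k(\zeta^{-1})-\sA_j(\zeta)\sR_k(\zeta^{-1}).
\]
The coefficient of $\zeta^s$ is the residue of $m_\alpha(\bl)$ at $a_j-a_k=-slt$. So by Proposition \ref{hexp}, $E_\bl=E_\bm$ implies $G^\alpha_{jk}(\bl)=G^\alpha_{jk}(\bm)$.

\begin{prop}
If $E_\bl=E_\bm$ with $\bl\neq\bm$, then every $\lambda^k$ has size at most $1$.
\end{prop}
\begin{proof}
Suppose that $\lambda^k$ has size $s\geq2$. Then $\lambda^k=\mu^k$ by Proposition \ref{samecore}. By Proposition \ref{irred} and Lemma \ref{galois}, we may assume that $\lambda^k[0]=(s)$.

Choose $j$ with $\lambda^j\neq\mu^j$. Exchanging $\bl$ and $\bm$ if necessary, we have $\lambda^j=\square_\rho$ with $\rho\neq0$. Take $\alpha=\alpha^{s-1}_{\rho0}$. By \eqref{reach} we have $\sR_k\neq0$, while $\sR_j=0$ for both tuples. So $G^\alpha_{jk}=-\sA_j(\zeta)\sR_k(\zeta^{-1})$, and $\lambda^j$, $\mu^j$ must have the same addable $\alpha$-sites. But $\square_\rho$ is the only diagram of size $1$ with an addable $\alpha$-site at level $0$. This is a contradiction.
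\end{proof}

\subsubsection{}\label{distinct}

Suppose now that all sizes are at most $1$, and take $\alpha=\alpha^0_{\rho\rho'}$. The pair $(\sR_j,\sA_j)$ is $(1,\zeta^{-1})$ for $\square_{\rho'}$, is $(\zeta^{-1},1)$ for $\square_\rho$, and is $(0,0)$ for the other diagrams. Therefore
\begin{equation}\label{table}
G^\alpha_{jk}(\bl)=
\begin{cases}
\zeta-\zeta^{-1}&\text{if }\lambda^j=\lambda^k=\square_{\rho'},\\
\zeta^{-1}-\zeta&\text{if }\lambda^j=\lambda^k=\square_\rho,\\
0&\text{otherwise}.
\end{cases}
\end{equation}

\begin{prop}
If $E_\bl=E_\bm$ with $\bl\neq\bm$, then $\bl$ is a rook placement.
\end{prop}
\begin{proof}
Choose $j$ with $\lambda^j=\square_\rho\neq\mu^j$. If $\lambda^k=\square_\rho$ for some $k\neq j$, then \eqref{table} would give $\mu^j=\square_\rho$. So $N_\rho(\bl)=1$.

Suppose that $\lambda^k=\lambda^{k'}=\square_{\rho'}$ for some $k\neq k'$. Then $\rho'\neq\rho$, and we put $\alpha=\alpha^0_{\rho\rho'}$. Let $S$ be the set of all tuples whose eigenvalue is a multiple root of $P$. By Propositions \ref{samecore} and \ref{small}, their diagrams have size at most $1$ and one common core, which is determined by $\bw-\sC\bv$.

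The polynomial $\prod_{\boldsymbol\nu\in S}(X-E_{\boldsymbol\nu})$ is the product of the repeated irreducible factors of $P$, taken with their multiplicities. By \ref{formula}, the power sums $\sum_SE_{\boldsymbol\nu}^{s+1}$ are therefore polynomials in $t,\hbar,a,\xi$ over $\C(z)$.

Take the coefficient of $\hbar^2$ in such a power sum, and then the coefficient of its double pole along $z^\alpha=1$. By Proposition \ref{hexp}, the terms coming from $(E'_{\boldsymbol\nu})^2$ are polynomial in $a$. Hence
\[
\sum_{\boldsymbol\nu\in S}\bar c_{\boldsymbol\nu}^{\,s}\,m_\alpha(\boldsymbol\nu)
\]
is polynomial in $a$ for every $s\geq0$.

Take its residue on the hyperplane $a_k-a_{k'}=-lt$, and let $s$ vary. By the Vandermonde determinant, the coefficients of $\zeta$ in $G^\alpha_{kk'}(\boldsymbol\nu)$ add up to zero, where the sum is over the $\boldsymbol\nu\in S$ with $\bar c_{\boldsymbol\nu}=\bar c_\bl$ on this hyperplane.

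By Lemma \ref{classical}, all these $\boldsymbol\nu$ have $N_\rho=1$. So the second case of \eqref{table} does not occur, and each coefficient is $0$ or $1$. The coefficient for $\boldsymbol\nu=\bl$ is $1$. This is a contradiction.
\end{proof}

\subsection{Main theorem}\label{main}

\begin{thm}
Let $\M(\bv,\bw)$ be a nonempty quiver variety of the cyclic quiver with $l\geq2$ vertices, and let $r$ be the dimension of the framing.
\begin{enumerate}
\item[(1)] Two distinct fixed points have the same joint eigenvalue for quantum multiplication by divisors if and only if they are rook placements on the same rows and columns.
\item[(2)] Divisors generate the localized $T$-equivariant quantMaulik and Okounkov's question is answered negatively by the following: divisors generate the quantum cohomology unless
\[
\bw=r\Lambda_\kappa,\qquad\bv=r\gamma+n\delta,\qquad2\leq n\leq\min(l,r),
\]
where $\gamma$ is the dimension vector of an $l$-core of charge $\kappa$. In these cases they generate a subring of codimension $\binom ln\binom rn(n!-1)$.
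\end{enumerate}
\end{thm}
\begin{proof}
The ``if'' part of (1) is Theorem \ref{rooks}. Conversely, two such fixed points are rook placements by Proposition \ref{distinct}. They occupy the same columns by Proposition \ref{samecore}, and the same rows by Lemma \ref{classical}.

Placements of $n$ rooks exist exactly when $\bw=r\Lambda_\kappa$, $\bv=r\gamma+n\delta$ and $n\leq\min(l,r)$. They fall into $\binom ln\binom rn$ classes, each with $n!$ elements. Now (2) follows from the last sentence of \ref{construction}.
\end{proof}

\begin{rem}
The exceptions do not contradict Conjecture 1 of \cite{MO}, which identifies the quantum cohomology with the algebra of transfer matrices. By Proposition \ref{construction}, the transfer matrices do separate the rook placements. The theorem shows that the conjecture cannot be deduced in general from the formula for divisors by way of generation.
\end{rem}

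\end{document}
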